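\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{main}{Main Theorem}
\newtheorem*{abs}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Hm}{\mathcal H}
\newcommand{\G}{\Gamma}
\newcommand{\Si}{\Sigma}
\newcommand{\La}{\Lambda}
\newcommand{\om}{\omega}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}
\title[Boundary regularity of soap films]{Boundary Regularity of Soap Film Solutions to Plateau's Problem in All Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Harrison and Pugh solved Plateau's problem for sets that span a boundary in the sense of linking numbers, and described the solutions away from the boundary. We describe them at the boundary. Our results hold in every dimension and codimension, and apply as well to sliding minimal sets that contain their boundary.

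\begin{abs}
Let $K$ be a $d$-dimensional soap film in $\R^n$ with $C^2$ boundary $\G$. Near a point of $\G$ where some tangent cone is a pair of half-planes, $K$ consists of two $C^{1,\alpha}$ sheets with a common edge, for every $\alpha<1/2$. Where this edge leaves $\G$ it is a triple junction, joined to $\G$ by a third sheet. If $\G$ lies on the boundary of a uniformly convex body, every point of $\G$ is regular. For arbitrary $\G$, the regular points are open and dense in $\G$.
\end{abs}
\end{abstract}
\maketitle

\section*{Introduction}

Let $M\subset\R^n$ be a closed orientable submanifold of codimension two. A compact set \emph{spans} $M$ if it meets every \emph{simple link}, that is, every embedded circle which links one component of $M$ once and has linking number zero with the others. Harrison and Pugh \cite{HP} proved that there is a spanning set of least area. Its core is almost everywhere an analytic minimal hypersurface, and for $n=3$ it obeys Plateau's laws. These statements concern the complement of $M$. We ask how the film meets $M$.

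\subsection*{History}
For mass minimizing currents there are three basic answers. Allard \cite{A2} proved regularity at points of density $1/2$, and hence along boundaries lying on a uniformly convex body. Hardt and Simon \cite{HS} proved full boundary regularity in codimension one. De Lellis, De Philippis, Hirsch and Massaccesi \cite{DDHM} proved that regular boundary points are dense in every codimension.

Soap films behave differently. Several sheets can reach the same boundary point, even on a convex body, and two sheets can merge into a triple junction which runs along the boundary, touching it and leaving it. For two-dimensional films, Lawlor and Morgan \cite{LM} proposed a list of boundary singularities. David \cite{D3} obtained local descriptions near several cones, including pairs of half-planes; this is the closest earlier work. De Lellis and Glaudo \cite{DG} recently classified the minimizing cones in $\R^3$ that contain a boundary line. In higher dimensions David \cite{D1,D2} proved Ahlfors regularity, rectifiability, compactness and monotonicity formulas, and Allard's theorem applies where a single sheet arrives. We know of no earlier theorem that describes a film of dimension three or more where a triple junction detaches from its boundary.

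\subsection*{Films and pinchings}
Let $2\le d<n$, let $U\subset\R^n$ be open, and let $\G\subset U$ be a relatively closed $C^2$ submanifold of dimension $d-1$, without boundary. We call $(K,\G)$ a \textbf{pair} if $\G\subset K$, the measure $\Hm^d\llcorner K$ is locally finite in $U$ with support $K$, and $K$ is Almgren minimal in $U\setminus\G$. The last condition means that
\begin{equation}\label{min}\tag{$*$}
\Hm^d(K\cap B)\le\Hm^d(\phi(K\cap B))
\end{equation}
for each ball $B\Subset U\setminus\G$ and each Lipschitz $\phi:B\to B$ equal to the identity off a compact set.

A \textbf{pinching} in a ball $B$ is a Lipschitz map $\phi=\phi_1$ that ends a continuous path of maps $\phi_s:B\to B$ with $\phi_0=\mathrm{id}$. We require that the $\phi_s$ fix $\G$ and the complement of one compact subset of $B$, and that $\phi_s$ is a homeomorphism for $s<1$. A pair is a \textbf{film} if \eqref{min} also holds for all pinchings in some ball about each point of $\G$.

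The cores of the Harrison--Pugh minimizers are films (Proposition \ref{hp}). A pinching is a sliding deformation in the sense of David, so every reduced sliding minimal set containing $\G$ is a film. This covers Reifenberg's minimizers and the supports of size minimizing currents when they contain $\G$; see \cite[\S1]{D1}.

\subsection*{Statement of the main result}
Fix $0<\alpha<1/2$. A point $p\in\G$ is \textbf{regular} if near $p$ the set $K$ has one of the following forms.
\begin{itemize}
\item[(I)] $K$ is a $C^{1,\alpha}$ manifold with boundary $\G$.
\item[(V)] $K=\G\cup J\cup\Si_0\cup\Si_1\cup\Si_2$, where the $\Si_i$ are disjoint smooth minimal submanifolds and $J$ is a $C^{1,\alpha}$ manifold of dimension $d-1$ through $p$, which meets the normal disc to $\G$ at $q$ in one point $j(q)$. The sets $\Si_1\cup J$ and $\Si_2\cup J$ are $C^{1,\alpha}$ manifolds with boundary $J$. The set $\Si_0$, which may be empty, meets the normal disc at $q$ in an arc from $q$ to $j(q)$ when $j(q)\ne q$, and misses it otherwise. Its tangent planes are $\alpha$-H\"older continuous. The three sheets meet at $120^\circ$ along $J\setminus\G$, and $\Si_1,\Si_2$ meet at an angle of at least $120^\circ$ along $J\cap\G$.
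\item[(Y)] $K$ is a union of three $C^{1,\alpha}$ manifolds with boundary $\G$, meeting at $120^\circ$.
\end{itemize}

\begin{main}
Let $(K,\G)$ be a film.
\begin{itemize}
\item[(a)] If some tangent cone to $K$ at $p\in\G$ is a union of two half-planes bounded by $T_p\G$, then $p$ is regular of type \textup{(V)}.
\item[(b)] Suppose $U=\R^n$ and $K$ is compact. If $p\in\G$ lies on the boundary of a closed ball containing $\G$, then $p$ is regular of type \textup{(I)} or \textup{(V)}. In particular, if $\G$ lies on the boundary of a uniformly convex body, every point of $\G$ is regular.
\item[(c)] The regular points form an open dense subset of $\G$. Outside a set of Hausdorff dimension at most $d-2$, every irregular point has a tangent cone made of three half-planes meeting at $120^\circ$ along $T_p\G$.
\end{itemize}
\end{main}

Parts (b) and (c) are the soap film counterparts of the theorems of \cite{A2} and \cite{DDHM} quoted above. Two questions remain open here. We do not describe $K$ near an arbitrary point with the three-sheeted cone of (c), so we do not bound the dimension of the whole irregular set. We also do not reach the exponent $\alpha=1/2$.

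\subsection*{Concepts and methods}
We estimate neither a height nor an excess. We work with $\beta=\rho|A|$, where $A$ is the second fundamental form and $\rho$ is the distance to the union of $\G$ and the triple junction. This quantity needs no comparison surface, so a single argument covers all widths of the third sheet. Its linearization is the Signorini problem, which accounts for the restriction $\alpha<1/2$.

Several ideas are borrowed. The monotonicity formula in Proposition \ref{rigid}, with an added half-plane, is David's \cite{D2}. Deducing a H\"older estimate from a Liouville theorem follows Simon \cite{S2}, with a truncated weight of a kind common in the study of obstacle problems. The test fields of Lemma \ref{flux} come from \cite{S1}, and Lemma \ref{wedge} is a version of Allard's convex barrier argument \cite{A2}.

\subsection*{Outline of the proof}
Section 1 lists the results we quote. Section 2 shows that the boundary of a film pulls with force at most one. Section 3 classifies the entire solutions of density at most one that have two sheets. It follows in Section 4 that near a pair of half-planes the film resembles such a solution at every scale. Section 5 prepares the linearization, and Section 6 proves that $\beta\lesssim\rho^\alpha$. The Main Theorem is deduced in Section 7.

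\section*{Notation}
\begin{itemize}
\item $\Theta(z,r)$ is $\Hm^d(K\cap B_r(z))$ divided by the volume of a $d$-disc of radius $r$, and $\Theta(z)=\Theta(z,0+)$.
\item $T_z$ is the tangent plane to $K$ at $z$. The distance $|T-P|$ between two planes is the norm of the difference of the orthogonal projections onto their directions.
\item Given a $(d-1)$-plane $L$ through $0$, we write $z=(y,x)\in L\times L^\perp$.
\item A \textbf{book} with axis $L$ is a union of finitely many distinct half-planes $L+\R_+\om_i$, with unit vectors $\om_i\perp L$. A \textbf{$Y$} is a book of three half-planes at $120^\circ$, or a translate of one.
\item A \textbf{fork} with axis $L$ is a set $L\times\big([0,\xi]\cup(\xi+\R_+\om_1)\cup(\xi+\R_+\om_2)\big)$, where either $\xi=0$ and $|\om_1+\om_2|\le1$, or $\xi\neq0$ and $\om_1+\om_2=\xi/|\xi|$. Its \textbf{stem} is $|\xi|$, and its \textbf{edges} are $L$ and $L+\xi$.
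\end{itemize}

\section{Basic results on minimal sets}

\begin{lem}[\cite{Alm}, {\cite[\S\S4, 5, 10, 22]{D1}}]\label{int}
An Almgren minimal set is rectifiable, its varifold is stationary, and $\Theta(z,r)\le C(n)$ whenever it is minimal in $B_{2r}(z)$. A local Hausdorff limit of reduced Almgren minimal sets is Almgren minimal, and the Hausdorff measures converge weakly.
\end{lem}

\begin{lem}[{\cite[\S3]{A2}}]\label{bdry}
For a pair there is a locally bounded field $\sigma$ on $\G$, normal to $\G$, with
\[
\int_K\dv_KX=-\int_\G\sigma\cdot X\qquad\text{for all }X\in C^1_c(U;\R^n).
\]
For $q\in\G$, the function $e^{C\kappa r}\Theta(q,r)$ is nondecreasing for small $r$, where $\kappa$ bounds the curvature of $\G$, and $\Theta(q)\ge1/2$. If $\G$ is a plane and $\Theta(q,\cdot)$ is constant, then $K$ is a cone with vertex $q$.
\end{lem}

For a book, $\sigma=\sum\om_i$. We call a pair \textbf{admissible} if $|\sigma|\le1$ almost everywhere.

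\begin{lem}\label{comp}
Let $(K_k,\G_k)$ be pairs in open sets exhausting $\R^n$, with locally bounded measures. Suppose $\G_k$ converges locally in $C^2$ to a plane $L$. Then a subsequence converges to a pair $(K,L)$, locally in Hausdorff distance and as varifolds of multiplicity one. A limit of admissible pairs is admissible.
\end{lem}

\begin{proof}
Away from $L$, apply Lemma \ref{int} and Allard's compactness theorem. By Lemma \ref{bdry}, the $\delta$-neighborhood of $\G_k$ locally carries measure $O(\delta)$, so no measure concentrates on $L$. The lower density bound gives $L\subset K$. The inequality $|\int_{K_k}\dv_{K_k}X|\le\int_{\G_k}|X|$ passes to the limit.
\end{proof}

\begin{lem}[Allard \cite{A1,A2}, Simon \cite{S1}]\label{eps}
Suppose that pairs converge as above in an open set $W$.
\begin{itemize}
\item[(a)] If $W$ misses the boundary and the limit is a plane, the convergence is locally smooth.
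\item[(b)] If $W$ misses the boundary and the limit is a $Y$, then locally the sets eventually consist of three $C^{1,\alpha}$ manifolds with a common boundary, and these converge in $C^1$.
\item[(c)] If the limit is a half-plane bounded by $L$, then locally the sets are eventually $C^{1,\alpha}$ manifolds with boundary $\G_k$, and they converge in $C^1$. This holds for any integral varifolds which are stationary off $\G_k$, give $\G_k$ no measure, and converge to a half-plane of multiplicity one.
\end{itemize}
\end{lem}

An interior point with a $Y$ as tangent cone is a \textbf{triple point}. The only one-dimensional Almgren minimal cones are the line and three rays at $120^\circ$. So the Federer--Almgren stratification, in the general form of \cite{W}, gives the following.

\begin{lem}\label{strat}
For a pair, the interior singular points other than triple points form a set of dimension at most $d-2$. So do the points $q\in\G$ at which no tangent cone is a book with axis $T_q\G$.
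\end{lem}

\section{Spanning sets and books}

\begin{prop}\label{hp}
The core $K$ of a Harrison--Pugh minimizer for $M$ is a film with $\G=M$.
\end{prop}

\begin{proof}
By \cite{HP}, $K$ spans $M$, contains $M$, and is Almgren minimal off $M$. It is rectifiable, so Hausdorff and spherical measure agree on $K$ and on its Lipschitz images. It remains to see that $\phi(K)$ spans $M$ for a pinching $\phi$. A simple link $\gamma$ missing $\phi(K)$ would miss $\phi_s(K)$ for $s$ near $1$. The loop $\phi_s^{-1}(\gamma)$ then misses $K$ and has the same linking numbers as $\gamma$. A small perturbation of it is a simple link missing $K$, which is impossible.
\end{proof}

\begin{lem}\label{angle}
If a book is a tangent cone to a film at a boundary point, any two of its half-planes make an angle of at least $120^\circ$. Hence it is a half-plane, a fork with stem $0$, or a $Y$, and $|\sum\om_i|\le1$.
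\end{lem}

\begin{proof}
Flatten $\G$ by a diffeomorphism tangent to the identity at the point. This changes areas in the blow-up sequence $K_k$ by factors tending to $1$. Suppose the smallest angle, between $\om_1$ and $\om_2$, is $2\theta<120^\circ$. Write $x=(a,x')$ with $x'=(b,c)$, so that $\om_{1}$ and $\om_2$ are $(\cos\theta,\pm\sin\theta,0)$. Choose $a_0>0$ so small that
\[
a_0+2\sqrt{(1-a_0)^2+\tan^2\theta}<2\sqrt{1+\tan^2\theta};
\]
this is possible because $2\cos\theta>1$. Put $N=(b^2\cot^2\theta+|c|^2/\eta^2)^{1/2}$, so that $N=a$ on the two rays. For small $\eta<a_0/2$, no other ray enters the cone $\{N\le(1+2\eta)a\}$.

Let $\tau(a)=(a-a_0)_+/(1-a_0)$. Inside that cone set $g(x)=(a,\lambda x'/N)$. Here $\lambda=\min(N,\tau(a))$ for $N\le(1+\eta)a$, and $\lambda$ is then affine in $N$ until it equals $N$ at $N=(1+2\eta)a$. Outside the cone set $g(x)=x$. The map $g$ is Lipschitz and is the identity for $a\ge2$. Since $\lambda$ is nondecreasing in $N$, the map $(1-s)\mathrm{id}+sg$ is a homeomorphism for $s<1$. It follows that
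\[
\phi(y,x)=(y,\,x+\chi(y)(g(x)-x))
\]
is a pinching, where $\chi:L\to[0,1]$ is $1$-Lipschitz, equals $1$ on $B_R$ and vanishes off $B_{R+1}$.

Outside the $\delta$-neighborhood of $L$, the sets $K_k$ converge smoothly to the book. Over $B_R$, the map $\phi$ sends the parts with $a\le a_0$ of both sheets into the same flat strip. By the choice of $a_0$, it therefore saves area at least $c_0R^{d-1}$ in the limit, with $c_0>0$. The $\delta$-neighborhood costs $O(\delta R^{d-1})$, and the region $R<|y|<R+1$ costs $O(R^{d-2})$. For large $R$ and small $\delta$ this contradicts \eqref{min}.

If there are $m$ half-planes, then $|\sum\om_i|^2\le m-m(m-1)/2$. The last assertion follows.
\end{proof}

\begin{cor}\label{adm}
Every film is admissible.
\end{cor}

\begin{proof}
By Lemma \ref{strat}, almost every $q\in\G$ is a Lebesgue point of $\sigma$ at which some tangent cone is a book. At such a point $\sigma(q)=\sum\om_i$.
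\end{proof}

\begin{lem}\label{wedge}
Let $(C,L)$ be a pair in which $C$ is a cone. Suppose $h(z)=x\cdot\nu\ge\varepsilon|x|$ on $C$, for some $\nu\perp L$ and $\varepsilon>0$. Then $C$ is a book.
\end{lem}

\begin{proof}
Let $w\perp L$, let $l(z)=x\cdot w$, and let $\psi\ge0$ be a radial cutoff. The fields $\psi lw$ and $\psi(l^2/h)\nu$ are Lipschitz on $C$ and vanish on $L$, so their divergences integrate to zero. Subtract the two identities. Since $z\in T_z$, both terms containing $\nabla\psi$ equal $\psi'l^2/|z|$, and they cancel. What remains is
\[
\int_C\psi\,h^2\,|\nabla_C(l/h)|^2=0 .
\]
Thus $x/h$ has zero tangential derivative, and $T_z=L+\R x$ almost everywhere. Testing with fields $\varphi v$, $v\in L$, now shows that $\Hm^d\llcorner C$ is invariant under translations along $L$. A cone with this invariance and locally finite measure is a book.
\end{proof}

\section{Entire solutions}

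\begin{prop}\label{rigid}
Let $(K,L)$ be an admissible pair in $\R^n$, with $0\in L$ and $\Theta(0,R)\le1$ for all $R$. Suppose that for some $R_0$, and all $y$ in a nonempty open set $D\subset L$, the set $K\cap(\{y\}\times\{|x|=R_0\})$ consists of two smooth points of $K$, at which the intersection is transverse. Then $K$ is a fork.
\end{prop}

\begin{proof}
Suppose first that $K$ has a triple point $Z$. After a translation along $L$, $Z=(0,\xi)$ with $\xi\ne0$. Put $e=\xi/|\xi|$. Let $H=L-\R_+e$, and let $W$ be the sum of the varifolds of $K$ and $H$. For $X=\psi(|z-Z|)(z-Z)$ with $\psi\ge0$,
\[
\delta W(X)=-\int_L(\sigma-e)\cdot X=|\xi|\int_L\psi\,(\sigma\cdot e-1)\le0 .
\]
The usual proof of the monotonicity formula shows that the density ratio of $W$ about $Z$ is nondecreasing, and that it can be constant only if $\sigma\cdot e=1$ almost everywhere. The ratio starts at $3/2$, and its limit at infinity is at most $1+1/2$. So it is constant and $\sigma=e$.

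Hence $W$ is stationary and is a cone with vertex $Z$. It therefore equals its tangent cone at $Z$, which is a $Y$ of multiplicity one. The half-plane $H$ lies in one sheet of this $Y$, so the axis of the $Y$ is $L+\xi$. Removing $H$ leaves a fork.

Now suppose that there are no triple points. By Lemma \ref{strat} and Sard's theorem, almost every $y\in D$ has these properties: some tangent cone at $y$ is a book, and $\{y\}\times(L^\perp\setminus\{0\})$ meets $K$ transversally in smooth points only. If $\Theta(y)<1$, that book is a half-plane. By Lemma \ref{eps}(c), $K\cap(\{y\}\times\{|x|\le R_0\})$ is then a compact $1$-manifold with three boundary points, which is impossible. So $\Theta(y)\ge1$.

By monotonicity, $K$ is a cone with vertex $y$ for almost every $y\in D$. It is therefore a book with two half-planes, and admissibility gives $|\om_1+\om_2|\le1$.
\end{proof}

\section{Structure at all scales}

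In Sections 4--6 we fix a film and a boundary point as in part (a) of the Main Theorem. We take this point to be $0$ and put $L=T_0\G$. Choose $r_k\to0$ so that $K_k=K/r_k$ converges to a book with two half-planes, and put $\G_k=\G/r_k$. The pairs $(K_k,\G_k)$ are admissible, and $\G_k$ has curvature $O(r_k)$. The symbol $o(1)$ denotes a quantity which tends to $0$ as $k\to\infty$, uniformly in the points and scales involved.

By monotonicity there are $R_k\to\infty$ with
\begin{equation}\label{dens}
\Theta_{K_k}(q,r)\le1+o(1)\qquad(q\in\G_k\cap B_{10},\ r\le R_k).
\end{equation}
We say that $K_k$ is \textbf{$\eta$-close at $(q,r)$} to a fork $F$ with axis $T_q\G_k$ if, inside $B_{1/\eta}$, each of the sets $(K_k-q)/r$ and $F$ lies within distance $\eta$ of the other.

\begin{prop}\label{scales}
There are $\eta_k\to0$ and, for large $k$ and $q\in\G_k\cap B_{10}$, numbers $t(q)\in\{0\}\cup\{2^{-i}:i\ge0\}$ with the following properties. For each dyadic $r\le1$ with $r\ge t(q)$, the set $K_k$ is $\eta_k$-close at $(q,r)$ to a fork with stem at most $3$. If $t(q)>0$, the fork at $r=t(q)$ has stem at least $1$.
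\end{prop}

\begin{proof}
It suffices to treat a fixed small $\eta$ and all large $k$. We claim that if $K_k$ is $\eta$-close at $(q,r)$ to a fork with stem at most $2$, where $r\le1$, then it is $\eta/4$-close there to a fork with stem at most $3$.

If not, take a limit of rescaled counterexamples. It is admissible, and by \eqref{dens} its density ratios at $0$ are at most $1$. It lies within $\eta$ of a fork with stem at most $2$. If $\eta$ is small, Lemma \ref{eps}(a) shows that it satisfies the hypothesis of Proposition \ref{rigid} with $R_0=10$. So the limit is a fork. Its stem is less than $3$, again because $\eta$ is small. This contradiction proves the claim.

The claim applies at $r=1$. If the fork it provides has stem at most $1$, it applies again at $r/2$. Otherwise we stop and put $t(q)=r$. If we never stop, we put $t(q)=0$.
\end{proof}

Note that $t(q)=o(1)$. By Lemmas \ref{comp} and \ref{eps}, at each of these scales $K_k$ is smoothly $o(1)$-close to the fork outside an $o(r)$-neighborhood of its edges. When the stem is bounded below, and in particular when $r=t(q)$, it is $o(1)$-close in $C^1$ up to both edges, on $B_{Rr}(q)$ for every fixed $R$.

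Consequently the normal disc to $\G_k$ at $q$ meets $K_k$ in a tree. This tree has a vertex $j(q)$, an arc from $q$ to $j(q)$, and two \textbf{branches} leaving $j(q)$. If $t(q)=0$, then $j(q)=q$. Otherwise $j(q)$ is a triple point and $|j(q)-q|$ is comparable to $t(q)$. All other points of the tree, apart from $q$, are smooth points of $K_k$.

Let $J$ be the set of points $j(q)$, and let $\Si_0$ be the union of the open arcs. Label the branches by the half-plane they approach at unit scale, and let $\Si_1,\Si_2$ be the unions of the open branches with each label. We call the $\Si_i$ the \textbf{sheets}. Each is open in $K_k$, since the branches and arcs cross the normal discs transversally and so depend continuously on $q$. On the sheets put
\[
\rho(z)=\dist(z,\G_k\cup J),\qquad \beta(z)=\rho(z)\,|A(z)| .
\]

\begin{lem}\label{geom}
The following hold in $B_3$.
\begin{itemize}
\item[(a)] $\beta=o(1)$, and each $T_z$ contains a $(d-1)$-plane at distance $o(1)$ from $L$.
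\item[(b)] The map $q\mapsto j(q)-q$ has Lipschitz constant $o(1)$. In particular, $J$ is a Lipschitz graph over $L$.
\item[(c)] $\Hm^d(K_k\cap B_r(z)\cap\{\rho<s\})\lesssim sr^{d-1}$ for $s\le r\le1$.
\item[(d)] Any two nearby points $z,z'$ of $\Si_1$, or of $\Si_2$, are joined in that sheet by a path $\gamma$ of length $\ell\lesssim|z-z'|$ such that $\rho(\gamma(s))\gtrsim\min(s,\ell-s)$, where $s$ is arclength. The same holds for points of $\Si_0\cap B_{Rt(q)}(q)$, with constants depending on $R$.
\end{itemize}
\end{lem}

\begin{proof}
(a) Let $q$ be the point of $\G_k$ nearest to $z$. If $|z-q|\ge5t(q)$, use smooth closeness at a dyadic scale $r$ with $5r\le|z-q|\le10r$. Otherwise use $C^1$ closeness at scale $t(q)$. In both cases $K_k\cap B_{c\rho(z)}(z)$ is a single minimal graph with slope $o(1)$ over a sheet of a fork, for a fixed $c>0$. Interior estimates give $\beta(z)=o(1)$.

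(b) Consider a sequence of pairs $q,q'$. If $|q-q'|\le\max(t(q),t(q'))$, use $C^1$ closeness at that scale. Otherwise take a dyadic $r$ comparable to $|q-q'|$, and pass to a subsequence. If the stem at $(q,r)$ stays bounded below, $C^1$ closeness applies again. If it tends to $0$, then $j(q)$ and $j(q')$ lie within $o(r)$ of $\G_k$, because there are no singular points elsewhere.

(c) Cover the two graphs $\G_k$ and $J$ by $O((r/s)^{d-1})$ balls of radius $s$. By Lemma \ref{int} and \eqref{dens}, the concentric balls of radius $2s$ each carry measure $O(s^d)$.

(d) If $|z-z'|<c\rho(z)$, use the graph from (a). Otherwise follow the branches through $z$ and $z'$ outward for a length $C|z-z'|$, with $C$ large and fixed. Along a branch, $\rho$ is comparable to the arclength from the vertex. At the scale reached, $K_k$ is close to a fork or a $Y$. The two endpoints have the same label, so they lie on the same nearly flat graph, well away from the edges, and can be joined there. The statement about $\Si_0$ follows from $C^1$ closeness at scale $t(q)$.
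\end{proof}

\section{Nearly flat sheets}

In this section we allow translations and dilations of $K_k$, and keep the notation. The quantity $\beta$ is unchanged by them. Fix $R\ge1$; constants may depend on $R$. We assume that $\beta\le E$, with $E$ small, on a ball large enough to contain the paths of Lemma \ref{geom}(d) between points of $B_R$.

Let $\Si$ be a sheet containing a point $a\in B_R$ with $\rho(a)\ge1/R$. Let $P$ be the affine tangent plane at $a$, and let $h(z)$ be the component of $z-a$ normal to $P$. Integrate $|A|\le E/\rho$ along the paths of Lemma \ref{geom}(d), and then integrate once more. For $z,z'\in\Si\cap B_R$ this gives
\begin{align}
|T_z-P|&\lesssim E\,(1+|\log\rho(z)|),\label{tilt}\\
|h(z)-h(z')|&\lesssim E\,|z-z'|\,\big(1+\big|\log|z-z'|\big|\big).\label{height}
\end{align}
By continuity, \eqref{height} extends to the edges of $\Si$. In particular $|h|\lesssim E$.

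\begin{lem}\label{edge}
Suppose $0\in J$, and suppose that $\Si_1$ and $\Si_2$ have such planes $P_1,P_2$, with $|P_1-P_2|$ bounded below. Write $J$ as a graph $y\mapsto\hat\jmath(y)$ over $L$. Let $\La$ be the affine map which agrees with $\hat\jmath$ at $0$ and at the vectors of an orthonormal basis of $L$. Then $|\hat\jmath-\La|\lesssim E$ on $B_R$. The plane of each sheet bounded by $J$ can be moved by $O(E)$ so that it contains the image of $\La$.
\end{lem}

\begin{proof}
The vector $v=\hat\jmath(y)-\La(y)$ lies in $L^\perp$. Its component normal to $P_i$ is the difference between $h_i\circ\hat\jmath$ and the affine interpolant of that function, so it is $O(E)$. Both planes nearly contain $L$, and they are a definite distance apart. Hence these two normal components control $|v|$. It follows that $h\circ\La=O(E)$ for each sheet bounded by $J$, which is the last claim.
\end{proof}

We also write $\La$ for the image of $\La$. We always move the planes as in the lemma; \eqref{tilt} and \eqref{height} remain true. Let $\om$ be the unit vector in $P$ that is normal to $\La$ and points into $\Si$. In the next lemma, $(y,x)$ are orthogonal coordinates along and normal to $\La$.

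\begin{lem}\label{flux}
Let $b\perp\La$ be a vector. Let $\varphi\in C_c^\infty(B_R)$ be independent of $x$ near $\La$. If $\Si=\Si_0$, suppose also that the support of $\varphi$ avoids $\G_k$. Then
\[
\int_\Si\dv_\Si(\varphi b)=-(b\cdot\om)\int_\La\varphi+O(E).
\]
Suppose that along a sequence $E\to0$, and that away from its edges $\Si$ is the graph over $P$ of $Eu_k$, where $u_k\to u$ smoothly on a limit sheet $S$. Then the error term equals
\[
E\int_S\nabla(u\cdot b)\cdot\nabla\varphi+o(E).
\]
\end{lem}

\begin{proof}
The integrand is $\nabla_\Si\varphi\cdot b$. In a thin tube $\{|x|<s\}$, the vector $\nabla\varphi$ is parallel to $\La$, hence to $P$, and is orthogonal to $b$. So the integrand is $O(|T_z-P|)$ there. By \eqref{tilt} and Lemma \ref{geom}(c), the tube contributes $O(Es|\log s|)$.

Outside the tube, $\Si$ is a graph of $C^1$ norm $O(E)$. Let $\nabla$ and $\nabla^\perp$ denote differentiation along and normal to $P$. Expanding the integrand and the area element over $P$ gives
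\[
b\cdot\nabla\varphi+E\,\nabla(u_k\cdot b)\cdot\nabla\varphi+E\,b\cdot\nabla(u_k\cdot\nabla^\perp\varphi)+O(E^2).
\]
The first term integrates to $-(b\cdot\om)\int_\La\varphi$. The third integrates to zero, because $\nabla^\perp\varphi=0$ near $\La$. For the first assertion keep $s$ fixed. For the second let $E\to0$ and then $s\to0$.
\end{proof}

\begin{cor}\label{three}
Suppose that $t=t(q)>0$ and that $\beta\le E$ on $B_{Ct}(q)$, for a suitable constant $C$. Then there are three half-planes $H_i$ with a common boundary and inward unit conormals $\om_i$, such that $|\om_0+\om_1+\om_2|\lesssim E$ and
\[
|T_z-H_i|\lesssim E\,(1+|\log(\rho(z)/t)|)\qquad\text{for }z\in\Si_i\cap B_{10t}(q).
\]
\end{cor}

\begin{proof}
Rescale so that $t=1$, and apply \eqref{tilt} and Lemma \ref{edge} at $j(q)$. Add the three identities of Lemma \ref{flux} for a function $\varphi$ supported near $j(q)$. The left sides sum to zero by stationarity.
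\end{proof}

\section{Decay of curvature}

We use two Liouville theorems. The first follows from the optimal regularity theorem for the Signorini problem.

\begin{lem}\label{sig}
Let $v\in W^{1,2}_{\rm loc}$ be continuous on $\R^{d-1}\times[0,\infty)$, harmonic in the interior, and nonnegative on the boundary. Suppose $\int\nabla v\cdot\nabla\varphi\ge0$ for all test functions $\varphi\ge0$, with equality when the trace of $\varphi$ is supported in $\{v>0\}$. If $|v|\lesssim(1+|z|)^{1+\alpha}$, then $v$ is affine.
\end{lem}

\begin{proof}
Athanasopoulos and Caffarelli \cite{AC} proved that such functions satisfy $[\nabla v]_{C^{1/2}(B^+_R)}\le CR^{-3/2}\sup_{B^+_{2R}}|v|$. Let $R\to\infty$ and use $\alpha<1/2$.
\end{proof}

\begin{lem}\label{liou}
Let $F$ be a half-plane, a $Y$, or a fork with positive stem. On each of its sheets $S_i$ let $u_i:S_i\to S_i^\perp$ be harmonic and continuous up to the edges. Suppose $|\nabla^2u_i|\lesssim(1+\rho)^\alpha/\rho$, where $\rho$ is the distance to the edges. Assume:
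\begin{itemize}
\item on an edge bounding one sheet, the trace of $u_i$ is affine;
\item on an edge bounding three sheets, each $u_i$ is the $S_i^\perp$-component of one vector function $\zeta(y)$ normal to the edge, and the inward conormal derivatives of the $u_i$ have constant sum, in the weak sense.
\end{itemize}
Then every $u_i$ is affine.
\end{lem}

\begin{proof}
Convolution in $y$ preserves the hypotheses and makes $u$ smooth up to the edges. The bound on $\nabla^2u$ gives polynomial growth. Let $w$ be a $y$-derivative of $u$ of order at least two. It satisfies the homogeneous edge conditions, so integration by parts against $\chi^2w$, for a cutoff $\chi$, leaves no edge terms. Hence
\[
\int_{F\cap B_R}|\nabla w|^2\lesssim R^{-2}\int_{F\cap B_{2R}}|w|^2 .
\]
Iterating, we find that all $y$-derivatives of high enough order vanish. So $u$ is a polynomial in $y$.

At a fixed distance from the edges, $\nabla^2u_i$ is bounded in $y$, hence independent of $y$. Since $u_i$ is harmonic, $\nabla^2u_i$ is then constant on $S_i$. On a half-plane it tends to $0$ as $\rho\to\infty$, so it vanishes there.

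On the strip of a fork, $\nabla_y^2u=0$ because one trace is affine, and then the second derivative across the strip vanishes by harmonicity. The mixed derivatives vanish on differentiating the conormal condition in $y$.
\end{proof}

\begin{thm}\label{decay}
For some large $k$, we have $\beta\le\rho^\alpha$ on the sheets of $K_k$ in $B_1$.
\end{thm}

\begin{proof}
\emph{Step 1: choice of a point and a scale.} For $\delta>0$ put
\[
N_{k,\delta}=\sup_{z\in B_2}\frac{(2-|z|)^\alpha\beta(z)}{(\rho(z)+\delta)^\alpha},
\]
where $z$ ranges over the sheets of $K_k$. This is finite by Lemma \ref{geom}(a). If the theorem fails, then for each large $k$ there is $\delta_k$ with $N_{k,\delta_k}>1$. Choose $z_k$ attaining at least half of this supremum. Put $E=E_k=\beta(z_k)$, $\rho_k=\rho(z_k)$ and $D_k=2-|z_k|$. Then
\[
\tfrac12\big((\rho_k+\delta_k)/D_k\big)^\alpha\le E\to0 ,
\]
so $\rho_k/D_k\to0$. Dilate by $1/\rho_k$, and put the origin at a point of $\G_k\cup J$ nearest to $z_k$. In the new coordinates $\rho(z_k)=1$ and $|A(z_k)|=E$. On balls exhausting $\R^n$ we have
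\begin{equation}\label{growth}
\beta\le4E(1+\rho)^\alpha .
\end{equation}
The curvature of $\G_k$ is now $O(r_k\rho_k)$. This is $o(E)$, because $E\gtrsim\rho_k^\alpha$. So on bounded sets $\G_k$ lies within $o(E)$ of a plane, in $C^1$.

From now on, estimates are locally uniform, and we pass to subsequences freely. By Section 4 and Lemma \ref{geom}(b), there are two cases. Either $t$ stays bounded below, and $K_k$ converges to a half-plane, a $Y$, or a fork with positive stem. Or $t\to0$ locally uniformly, and $K_k$ converges to a fork with stem $0$.

Each sheet $S_i$ of the limit is approximated by a sheet $\Si_i$, to which Section 5 applies on every bounded set. Away from its edges, $\Si_i$ is the graph of $Eu_{i,k}$ over a plane $P_i$. By elliptic estimates the $u_{i,k}$ converge smoothly to a harmonic function $u_i:S_i\to S_i^\perp$ with $|\nabla^2u_i|\lesssim(1+\rho)^\alpha/\rho$. By \eqref{tilt} and \eqref{height}, $u_i$ is in $W^{1,2}_{\rm loc}$ and continuous up to the edges, and its trace is the limit of $h_i/E$ on the edges of $\Si_i$. When $S_i$ is a half-plane, $|u_i|\lesssim(1+|z|)^{1+\alpha}$.

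Since $|A(z_k)|=E$, some $u_i$ is not affine. We shall show that all of them are. Note first that if an edge of $\Si_i$ lies within $o(E)$ of $\G_k$, the corresponding trace of $u_i$ is a limit of affine functions, hence affine.

Whenever $\Si_1$ and $\Si_2$ converge to half-planes at $120^\circ$, we apply Lemma \ref{edge} at a point of $J$. It gives planes $\La=\La_k$. By its proof and \eqref{height}, $(\hat\jmath-\La)/E$ converges locally uniformly to a function $\zeta$ with values in $L^\perp$. The trace of $u_i$ on this edge is the $S_i^\perp$-component of $\zeta$.

\emph{Step 2: $t$ bounded below.} If the limit has a triple edge, add the three identities of Lemma \ref{flux} and use stationarity. This shows that $E^{-1}\sum\om_i$ converges to a vector $c$, and that
\[
\sum_i\int_{S_i}\nabla(u_i\cdot b)\cdot\nabla\varphi=(b\cdot c)\int_\La\varphi .
\]
This is the conormal condition of Lemma \ref{liou}. The other hypotheses of that lemma were checked in Step 1. So all $u_i$ are affine.

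\emph{Step 3: $t\to0$, and the limit angle exceeds $120^\circ$.} If $t(q)>0$, then at scale $t(q)$ the sheets $\Si_1,\Si_2$ make an angle of $120^\circ+o(1)$. Comparing with unit scale by \eqref{tilt}, we get $E|\log t(q)|\ge c>0$. So $J$ lies within $Ce^{-c/E}=o(E)$ of $\G_k$. Both traces are affine, and Lemma \ref{liou}, applied to each half-plane, shows that $u_1$ and $u_2$ are affine.

\emph{Step 4: $t\to0$, and the limit angle is $120^\circ$.} Use orthogonal coordinates $(y,x)$ adapted to $\La$. Put $f=\om_1+\om_2$ and $e=f/|f|$, and let $\Pi$ be the plane through $\La$ containing the direction $e$. We first claim that
\begin{equation}\label{strip}
|T_z-\Pi|\lesssim E\,(1+|\log\rho(z)|)\qquad(z\in\Si_0).
\end{equation}
Let $z$ lie on the arc from $q$ to $j(q)$, and put $t=t(q)$, so that $\rho(z)\lesssim t$. We may assume that $E|\log t|$ is small, since otherwise \eqref{strip} is trivial. Apply Corollary \ref{three} at $q$. By \eqref{tilt}, the planes of $H_1$ and $H_2$ are within $O(E|\log t|)$ of $P_1$ and $P_2$. So the direction of their common boundary and their conormals are within $O(E|\log t|)$ of those of $\La,\om_1,\om_2$. The signs of the conormals agree by continuity along the branches. As the three conormals sum to $O(E)$, the plane of $H_0$ is within $O(E|\log t|)$ of $\Pi$. This proves \eqref{strip}. The argument also shows that the arc has direction $e+o(1)$ when $t\ge E^2$.

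Integrate \eqref{strip} along the arc. The component of $j(q)-q$ normal to $\Pi$ is $O(Et|\log t|)=o(E)$. Since $\G_k$ is within $o(E)$ of a plane, the component of $\zeta$ normal to $\Pi$ is affine. It vanishes at the $d$ interpolation points of Lemma \ref{edge}, so it is zero. Thus $\zeta=g(y)e$ for a scalar function $g$; here and below $e$ also denotes its limit.

The $S_i^\perp$-component of $e$ has squared length $3/4$. The part of $u_i$ orthogonal to that component has zero trace, so it is affine. Identify both limit sheets with $\R^d_+=\R^{d-1}\times[0,\infty)$. The functions $w_i=\frac43u_i\cdot e$ both have trace $g$, so $w_1-w_2$ is affine. It remains to show that $w=(w_1+w_2)/2$ is affine.

We use test functions $\varphi(y,|x|)$ that are independent of $x$ near $\La$. These are dense in $W^{1,2}(\R^d_+)$. Lemma \ref{flux} gives
\begin{equation}\label{two}
\int_{\Si_1\cup\Si_2}\dv(\varphi e)=-|f|\int_\La\varphi+\tfrac32E\int_{\R^d_+}\nabla w\cdot\nabla\varphi+o(E).
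\end{equation}
Put $\lambda_k=(1-|f|)/E$ and $s=x\cdot e$. On $J$ we have $s=Eg(y)+o(E)$. On $\G_k$ we have $s=-E\ell_k(y)+o(E)$, for an affine function $\ell_k$. By what we know about the direction of the arcs,
\begin{equation}\label{width}
\ell_k+g\ge-o(1),\qquad t\lesssim E(\ell_k+g)+o(E).
\end{equation}
The first inequality holds on every bounded set, and $\ell_k$ is affine. So either $\ell_k\to+\infty$ locally uniformly, or $\ell_k$ converges to an affine function $\ell$ with $\ell+g\ge0$. In the first case put $\ell=+\infty$.

\emph{Step 5: the edge condition where the junction is detached.} Suppose $\ell(y_0)+g(y_0)>0$, and put $g_0=g(y_0)$. Choose $\delta>0$ and a ball $D$ about $y_0$ such that, over $D$ and for large $k$,
\[
s\ge E(g_0-\delta)\ \text{ on }J,\qquad s\le E(g_0-4\delta)\ \text{ on }\G_k .
\]
Let $\chi(s)$ increase smoothly from $0$ to $1$ on the interval $[E(g_0-3\delta),E(g_0-2\delta)]$. Suppose $\varphi(\cdot,0)$ is supported in $D$. The field equal to $\chi\varphi e$ on $\Si_0$, and to $\varphi e$ on $\Si_1\cup\Si_2\cup J$, vanishes near $\G_k$. Locally it is the restriction of a smooth field. So its divergence has integral zero over $K_k$.

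On $\Si_0$ that divergence is
\[
\chi'\varphi\,|\nabla_{\Si_0}s|^2+\chi\,\nabla_{\Si_0}\varphi\cdot e .
\]
Where $\chi'\ne0$ we have $\rho\ge\delta E$. By \eqref{strip}, $\Si_0$ is there a graph over $\Pi$ with slope $O(E|\log E|)$. It is a single graph, because each arc crosses this zone once. So the first term integrates to $\int_\La\varphi+O(E^2\log^2E)$. The second term is $o(1)$ by Lemma \ref{geom}(a), and it is supported in a set of measure $O(E)$.

Add these contributions to \eqref{two} and divide by $E$. We find that $\lambda_k$ has a finite limit $\lambda$, and that
\begin{equation}\label{eq}
\tfrac32\int_{\R^d_+}\nabla w\cdot\nabla\varphi+\lambda\int_\La\varphi=0 .
\end{equation}
By a partition of unity, \eqref{eq} holds whenever the trace of $\varphi$ is supported in $\{\ell+g>0\}$.

\emph{Step 6: conclusion.} If $\ell+g\equiv0$, then $w$ has affine trace, so $w$ is affine. Otherwise Step 5 provides $\lambda$. Let $x_d$ be the last coordinate of $\R^d_+$.

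If $\ell=+\infty$, then by \eqref{eq} the function $w-\frac23\lambda x_d$ satisfies the Neumann condition. Its even extension is harmonic with subquadratic growth, so $w$ is affine.

Finally suppose that $\ell$ is finite. By \eqref{width}, $t=O(E)$. So $\Si_0$ has measure $O(E)$, and $\G_k$ is a graph over $\La$ with slope $O(E)$. For $\varphi\ge0$, admissibility gives
\[
\int_{K_k}\dv(\varphi e)=-\int_{\G_k}\varphi\,\sigma\cdot e\ge-\int_\La\varphi-o(E).
\]
By Lemma \ref{geom}(a), $\Si_0$ contributes $o(E)$ to the left side. Comparing with \eqref{two}, we see that the left side of \eqref{eq} is nonnegative for every $\varphi\ge0$. Therefore
\[
v=w+\ell(y)-\tfrac23\lambda x_d
\]
satisfies the hypotheses of Lemma \ref{sig}, and $w$ is affine.

In every case all the $u_i$ are affine. This contradicts Step 1.
\end{proof}

\section{Regularity}

\begin{proof}[Proof of part \textup{(a)} of the Main Theorem]
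Fix $k$ as in Theorem \ref{decay}, and work with $K_k$ in a small ball about $0$. Then $|A|\le\rho^{\alpha-1}$. Integrating along the paths of Lemma \ref{geom}(d) gives
\[
|T_z-T_{z'}|\lesssim|z-z'|^\alpha
\]
on $\Si_1$, on $\Si_2$, and on each set $\Si_0\cap B_{10t(q)}(q)$. In particular the tangent planes of $\Si_1$ and $\Si_2$ extend H\"older continuously to $J$. The tangent cone at $0$ is therefore unique, and it is the given book.

If its angle exceeds $120^\circ$, there are no triple points near $0$, and $J=\G_k$ there. If its angle is $120^\circ$, apply Lemma \ref{edge} at each point of $J$ near $0$ and each small scale $r$, with $E\simeq r^\alpha$. It shows that $\hat\jmath$ is within $O(r^{1+\alpha})$ of an affine map on every ball of radius $r$. By Campanato's criterion, $J$ is of class $C^{1,\alpha}$.

Let $P_i$ be the limiting tangent plane of $\Si_i$ at $0$, for $i=1,2$. Integrating along the same paths shows that, near $0$, the projection of $\Si_i\cup J$ to $P_i$ is bi-Lipschitz. The branches leave $J$ on one side, so the image is one side of the projection of $J$. Hence $\Si_i\cup J$ is a $C^{1,\alpha}$ graph over a $C^{1,\alpha}$ domain.

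At a triple point $j(q)$, stationarity forces angles of $120^\circ$. The tangent plane of $\Si_0$ there is spanned by $T_{j(q)}J$ and the sum of the conormals of $\Si_1$ and $\Si_2$. So it depends H\"older continuously on $q$. It differs from the tangent planes along the arc at $q$ by $O(t(q)^\alpha)$. Two points of $\Si_0$ either lie in a common ball $B_{10t(q)}(q)$, or are at a distance at least comparable to the lengths of both their arcs. In either case the H\"older estimate follows. The angle condition on $J\cap\G$ is Lemma \ref{angle}.
\end{proof}

\begin{proof}[Proof of part \textup{(b)}]
Let $\nu$ be the inward unit normal of the ball at $p$. Then $\nu\perp T_p\G$, and $\nu\cdot(q-p)\ge c|q-p|^2$ for $q\in\G$. Since $\G$ is compact and $C^2$, we have $|w\cdot(q-p)|\le C|q-p|^2$ for every unit vector $w\perp T_p\G$. So with $\varepsilon=c/C$, the linear function $(\nu+\varepsilon w)\cdot(z-p)$ is nonnegative on $\G$.

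A compact set that is stationary off $\G$ lies in the convex hull of $\G$, so this function is nonnegative on $K$. Hence every tangent cone at $p$ satisfies the hypothesis of Lemma \ref{wedge}, and is a book with $\om_i\cdot\nu>0$ for all $i$. It is not a $Y$, since the conormals of a $Y$ sum to zero. By Lemma \ref{angle} it has one or two half-planes. Apply Lemma \ref{eps}(c) in the first case and part (a) in the second.
\end{proof}

\begin{proof}[Proof of part \textup{(c)}]
The regular set is open by its definition and Lemma \ref{eps}(c). By Lemmas \ref{strat} and \ref{angle}, outside a set of dimension at most $d-2$, each point of $\G$ has a tangent cone which is a book with one, two or three half-planes. In the first two cases the point is regular. This proves the second assertion.

To prove density, suppose that a nonempty open set $O\subset\G$ contains no regular point. Then almost every point of $O$ has a $Y$ as tangent cone. By upper semicontinuity, $\Theta\ge3/2$ throughout $O$. Fix $p\in O$ with $\Theta(p)=3/2$.

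Consider any limit of $(K-q_i)/s_i$, with $q_i\in\G$, $q_i\to p$ and $s_i\to0$. Its density ratios at boundary points are at most $3/2$, and its density is at least $3/2$ at every boundary point. So it is a cone with vertex at each boundary point, that is, a book with three half-planes of multiplicity one.

By Lemma \ref{eps}(a), each small normal disc near $p$ therefore meets $K\setminus\G$ in three disjoint smooth arcs, which depend continuously on the disc. Thus near $p$ the set $K\setminus\G$ splits into three relatively closed minimal submanifolds. Each is stationary off $\G$ and has a half-plane of multiplicity one as a tangent cone at $p$. By Lemma \ref{eps}(c), each is a $C^{1,\alpha}$ manifold with boundary $\G$. By Lemma \ref{angle} they meet at $120^\circ$. So $p$ is regular, a contradiction.
\end{proof}

With Proposition \ref{hp} we obtain the boundary counterpart of the regularity theorem of \cite{HP}.

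\begin{cor}
Let $M\subset\R^n$, $n\ge3$, be a smooth closed orientable submanifold of codimension two, and let $K$ be the core of a least area set spanning $M$. Then $K$ is regular at an open dense set of points of $M$. If $M$ lies on the boundary of a uniformly convex body, then $K$ has the form \textup{(I)} or \textup{(V)} near every point of $M$.
\end{cor}

\begin{thebibliography}{DDHM}
\bibitem[A1]{A1} W. K. Allard, \emph{On the first variation of a varifold}, Ann. of Math. \textbf{95} (1972).
\bibitem[A2]{A2} W. K. Allard, \emph{On the first variation of a varifold: boundary behavior}, Ann. of Math. \textbf{101} (1975).
\bibitem[Alm]{Alm} F. J. Almgren, \emph{Existence and regularity almost everywhere of solutions to elliptic variational problems with constraints}, Mem. Amer. Math. Soc. \textbf{165} (1976).
\bibitem[AC]{AC} I. Athanasopoulos and L. Caffarelli, \emph{Optimal regularity of lower dimensional obstacle problems}, Zap. Nauchn. Sem. POMI \textbf{310} (2004).
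\bibitem[D1]{D1} G. David, \emph{Local regularity properties of almost- and quasiminimal sets with a sliding boundary condition}, Ast\'erisque \textbf{411} (2019).
\bibitem[D2]{D2} G. David, \emph{A monotonicity formula for minimal sets with a sliding boundary condition}, Publ. Mat. \textbf{60} (2016).
\bibitem[D3]{D3} G. David, \emph{A local description of 2-dimensional almost minimal sets bounded by a curve}, Ann. Fac. Sci. Toulouse Math. \textbf{31} (2022).
\bibitem[DDHM]{DDHM} C. De Lellis, G. De Philippis, J. Hirsch and A. Massaccesi, \emph{On the boundary behavior of mass-minimizing integral currents}, Mem. Amer. Math. Soc. \textbf{291} (2023).
\bibitem[DG]{DG} C. De Lellis and F. Glaudo, \emph{Boundary Plateau laws I, II}, arXiv:2610.37559 and arXiv:2610.37560.
\bibitem[HS]{HS} R. Hardt and L. Simon, \emph{Boundary regularity and embedded solutions for the oriented Plateau problem}, Ann. of Math. \textbf{110} (1979).
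\bibitem[HP]{HP} J. Harrison and H. Pugh, \emph{Existence and soap film regularity of solutions to Plateau's problem}, Adv. Calc. Var. \textbf{9} (2016).
\bibitem[LM]{LM} G. Lawlor and F. Morgan, \emph{Curvy slicing proves that triple junctions locally minimize area}, J. Differential Geom. \textbf{44} (1996).
\bibitem[S1]{S1} L. Simon, \emph{Cylindrical tangent cones and the singular set of minimal submanifolds}, J. Differential Geom. \textbf{38} (1993).
\bibitem[S2]{S2} L. Simon, \emph{Schauder estimates by scaling}, Calc. Var. Partial Differential Equations \textbf{5} (1997).
\bibitem[W]{W} B. White, \emph{Stratification of minimal surfaces, mean curvature flows, and harmonic maps}, J. Reine Angew. Math. \textbf{488} (1997).
\end{thebibliography}
\end{document}
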